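\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{assump}[thm]{Assumption}
\numberwithin{equation}{section}
\newcommand{\ve}{\varepsilon}
\newcommand{\vr}{\varrho}
\newcommand{\E}{\mathbb E}
\newcommand{\rr}{\mathbb R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\fe}{\mathfrak e}
\newcommand{\bg}{\mathrm{bg}}
\newcommand{\dv}{\operatorname{div}}

\title[Phonon velocity to all orders]{Phonon Velocity of the Weakly Coupled Bose Gas to All Orders in the Thermodynamic Limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the exact ground state of a weakly coupled, dense Bose gas in dimension $d\le3$, with a smooth potential of positive type. The thermodynamic limit is taken at fixed coupling $\kappa$. We prove that the dynamical structure factor concentrates on a phonon line, down to momenta as small as any power of $\kappa$. The phonon velocity has a complete asymptotic expansion in $\kappa$, and it agrees to all orders with the thermodynamic speed of sound. Its first two terms are those found by Derezi\'nski and Pettinari in second order perturbation theory.
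\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Bogoliubov \cite{B} described a Bose gas with density $n$ and pair potential $\kappa v$ by quasiparticles with energy
\begin{equation}
\omega_\bg(k)=\sqrt{\frac{|k|^4}4+\nu\frac{\hat v(k)}{\hat v(0)}|k|^2},\qquad \nu=\kappa n\hat v(0).
\end{equation}
At small momenta these are phonons with velocity $\sqrt\nu$. We study the regime $\kappa\to0$ with $v$ and $\nu$ fixed, where this approximation should be accurate. Derezi\'nski and Pettinari \cite[Theorem 1.1]{DP} computed the next term for $d=3$. They showed that the real part of the order $\kappa$ shift, given by perturbation theory around the Bogoliubov Hamiltonian, is linear at small momenta. The corrected velocity is $c_0+c_1\kappa$, where
\begin{equation}\label{c1}
c_0=\sqrt\nu,\qquad c_1=-\frac{\hat v(0)\sqrt\nu}{16}\int\frac{dp}{(2\pi)^d}\frac{\hat v(p)^2}{\hat v(0)^2}\frac{|p|^4}{\omega_\bg(p)^3}.
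\end{equation}

Their theorem concerns one coefficient of a formal series. In the thermodynamic limit there is no gap and the perturbation is extensive, so it is not clear that this coefficient describes the gas. We prove that it does, and we continue the expansion to all orders.

We first say how the dispersion relation of the full system is measured. On the torus $\Lambda_L$ of side $L$ let
\[
H=-\frac12\sum_{i=1}^N\Delta_i+\kappa\sum_{i<j}v^L(x_i-x_j),
\]
where $v^L$ is the periodization of $v$. Let $\Psi$ be its normalized ground state and $E$ its energy. For nonzero $k\in\Xi_L=\frac{2\pi}L\mathbb Z^d$ put $\rho_k=\sum_je^{ik\cdot x_j}$ and
\begin{equation}
\pi_k(d\omega)=\frac{2\omega}{N|k|^2}\big(\rho_k\Psi\,\big|\,1_{d\omega}(H-E)\rho_k\Psi\big).
\end{equation}
This is the {\em dynamical structure factor}, normalized to a probability measure by the $f$-sum rule. It is supported on excitation energies of momentum $k$. The thermodynamic limit means $L\to\infty$ and $N/L^d\to n$, at fixed $\kappa$.

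The argument has four steps.
\begin{enumerate}
\item We view $-\log\Psi$ as a function of the density field. We add a damping term of size $m$ to its equation and solve it in a power series.
\item A cancellation due to Galilean invariance bounds the gradients of all coefficients by powers of $|\log m|$. Hence $m$ can be any power of $\kappa$.
\item Local density fluctuations in $\Psi$ are small, uniformly in $L$. An energy comparison then shows that the truncated series approximates $\nabla\log\Psi$.
\item We solve the resolvent equation for a density wave in the same way. The linear part of the solution gives the dispersion relation, and the rest is small.
\end{enumerate}

Our main result is the following.

\begin{thm}\label{main}
Let $d\le3$ and let $v$ satisfy Assumption \ref{ass}. There are real numbers $c_0,c_1,c_2,\dots$, depending only on $v$ and $\nu$ and beginning with \eqref{c1}, with the following property. Put
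\[
c^{(J)}=\sum_{j<J}c_j\kappa^j,\qquad \Omega_J(k)=\sqrt{\omega_\bg(k)^2+\big((c^{(J)})^2-\nu\big)|k|^2}.
\]
Fix $A\ge1$, $J\ge A+1$ and $\delta>0$. For all sufficiently small $\kappa$ and all $k_0\in\rr^d$ with $\kappa^A\le|k_0|\le1$,
\begin{equation}\label{mainest}
\limsup_{L\to\infty}\frac1{\#\mathcal B}\sum_{k\in\mathcal B}\int\min\Big\{1,\Big(\frac{\omega}{\Omega_J(k)}-1\Big)^2\Big\}\pi_k(d\omega)\le C\kappa^{1-\delta}|k_0|^2 .
\end{equation}
Here $\mathcal B=\{k\in\Xi_L:|k-k_0|\le\kappa^{2A}\}$, and $C$ does not depend on $\kappa$ or $k_0$.
\end{thm}

Note that $\Omega_J(k)=c^{(J)}|k|(1+O(|k|^2))$. Taking $|k_0|=\kappa^A$ with integer $A$, we see that almost all of the spectral weight sits at $\omega/|k|=c^{(A)}+O(\kappa^A)$. Thus every coefficient $c_j$ can be read off from the true spectrum.

The second result identifies the velocity. Let $e(\cdot)$ be the ground state energy per volume in the thermodynamic limit, as a function of the density at fixed $\kappa v$. The thermodynamic speed of sound is $\sqrt{ne''(n)}$. As we do not know that $e$ is twice differentiable, we use a second difference.

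\begin{thm}\label{sound}
Under Assumption \ref{ass}, for every $J\ge2$ and $h=n\kappa^J$,
\[
n\,\frac{e(n+h)-2e(n)+e(n-h)}{h^2}=(c^{(J)})^2+O(\kappa^J).
\]
\end{thm}

We do not need the rotational invariance and the convexity condition of \cite{DP}, and we include $d=1,2$. On the other hand, we require more regularity than \cite{DP}, as well as $\hat v\ge0$.

Ideally one would let $k\to0$ at fixed $\kappa$ and find concentration at exactly $\sqrt{ne''(n)}\,|k|$. We do not prove this. Our momenta are bounded below by an arbitrary power of $\kappa$ and are averaged over a very small ball. We also make no claim that the series converges, or that the phonon line is the bottom of the spectrum.

The correction to the velocity in the dilute limit is due to Beliaev \cite{Be}. Gavoret and Nozi\`eres \cite{GN} derived the equality of the phonon and sound velocities to all orders in diagrammatic perturbation theory. The infrared divergences of that expansion were treated by renormalization group methods in \cite{Ben,PCDS}. Theorems \ref{main} and \ref{sound} give a version of the Gavoret--Nozi\`eres identity for the $N$-body Hamiltonian, with error bounds.

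For the mean-field limit in a fixed volume, Bogoliubov's spectrum was established in \cite{S} and expanded to all orders in \cite{BPS}. Slowly growing volumes were treated in \cite{DN}. In the thermodynamic limit, the energy of a weakly coupled dense gas was studied in \cite{GS}, and conjectures about the spectrum are discussed in \cite{CDZ}. The recent preprints \cite{OA} treat condensation and depletion of the dilute gas in this limit. We do not use condensation.

The expansion of $\log\Psi$ in density variables goes back to Bogoliubov and Zubarev \cite{BZ}, and the use of $\rho_k\Psi$ as a phonon to Feynman \cite{F}. Reatto and Chester \cite{RC} related the long range part of $\log\Psi$ to the speed of sound. We borrow the damped equation from discounted stochastic control \cite{FS}, a tiling of periodic states from Robinson \cite{R}, and a method for moment bounds from \cite{AS}.

Section \ref{s2} rewrites the Hamiltonian in density variables. In Section \ref{s3} we construct an approximate ground state, and in Section \ref{s4} we deduce both theorems. The estimates on density fluctuations are postponed to Section \ref{s5}, and those on the coefficients of the series to Section \ref{s6}.

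\section{Hamiltonian in density variables}\label{s2}

\subsection{The Hamiltonian}

\begin{assump}\label{ass}
The potential $v$ is a real, even Schwartz function on $\rr^d$, $d\in\{1,2,3\}$, with $\hat v\ge0$ and $\hat v(0)>0$.
\end{assump}

Put $\ve=1/n=\kappa\hat v(0)/\nu$ and $w=\nu v/\hat v(0)$. Then $\kappa v=\ve w$, the function $w$ is fixed, and $\hat w(0)=\nu$. We allow $N=n(1+s)L^d$ with $|s|\le2\ve$ and $L\ge1$. Functions on $\Lambda_L$ are identified with periodic functions on $\rr^d$. The density field and its fluctuation are
\[
\vr=\ve\sum_i\delta_{x_i},\qquad\sigma=\vr-1,\qquad\sigma(\phi)=\int_{\Lambda_L}\phi\,\sigma .
\]
Up to a constant, $H$ equals $\mathcal H=-\frac12\sum\Delta_i+\frac1{2\ve}\langle\sigma,w*\sigma\rangle$. With $\fe=\ve L^{-d}\inf\operatorname{sp}\mathcal H$ we have
\begin{equation}\label{red}
L^{-d}E=n\Big(\fe+\frac\nu2+\nu s-\frac\ve2(1+s)w^L(0)\Big).
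\end{equation}

By the Perron--Frobenius theorem, $\Psi=e^{-U}$ is positive and translation invariant, and $E$ is also the lowest eigenvalue on the unsymmetrized space $L^2(\Lambda_L^N)$. We write $\E$ and $\|\cdot\|_p$ for expectations and norms with respect to $\Psi^2$. Spatial norms are written $\|\cdot\|_{L^p}$. The map $F\mapsto F\Psi$ identifies $H-E$ with
\[
\cL=-\tfrac12\Delta+\nabla U\cdot\nabla,\qquad\text{whose quadratic form is}\quad D(F)=\tfrac12\E|\nabla F|^2 .
\]
We write $X\prec Y$ if $|X|\le C_\delta\ve^{-\delta}Y$ for every $\delta>0$, and $O(\ve^\infty)$ for a quantity which is $O(\ve^p)$ for every $p$. Constants never depend on $L$ or $s$.

\subsection{Density fluctuations}

Let $G$ be the Bessel kernel, $\hat G=(1+|k|^2)^{-4}$. It is positive and satisfies $|\nabla G|+|\nabla^2G|\le CG$. Its derivatives of order at most $7$ are integrable. We measure fluctuations by $y=G*\sigma$, so that $1+y=G*\vr>0$.

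\begin{prop}\label{mom}
For small $\ve$ and every $p<\infty$,
\[
\|y(x)\|_p\le C_p\ve^{1/16},\qquad\|y(x)\|_2^2\le C\ve,\qquad\|\nabla_1U\|_4\le C .
\]
\end{prop}

The proof is in Section \ref{s51}. We often use the following consequence of Markov's inequality. If $\|X\|_4\le\ve^{-C}$ and $\|Y\|_p\prec\ve^{1/16}$ for all $p$, then splitting at $|Y|=\ve^{1/20}$ gives
\begin{equation}\label{prod}
\|XY\|_2\le\ve^{1/20}\|X\|_2+O(\ve^\infty).
\end{equation}

\section{Approximate ground state}\label{s3}

\subsection{Polynomials in the density}

A {\em kernel} of degree $j$ is a smooth function $K(x_1,\dots,x_j)$ on $(\rr^d)^j$, invariant under simultaneous translations. We put
\[
\|K\|=\int|K(0,x_2,\dots,x_j)|\,dx_2\cdots dx_j,\qquad K(\sigma)=\int_{\Lambda_L\times\rr^{d(j-1)}}K\,\sigma^{\otimes j}.
\]
A kernel of degree $0$ is a number, and then $K(\sigma)=KL^d$. We symmetrize kernels freely and write $K'(x)$, $K''(x,x')$ for functional derivatives. We also use kernels with an extra variable $x_0$, which is paired with a test function $\phi$. The symbol $\nabla K$ denotes the gradient in any one of the variables paired with $\sigma$.

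Our kernels depend on a parameter $0<m\le\frac12$. Let $\varpi=1+\max_{a,b}|x_a-x_b|$. For $i=0,1$ we write $K\in\cK_i$ if
\[
\|\varpi^i\partial^\alpha K\|\le C_\alpha|\log m|^{C_\alpha}\quad\text{for all }\alpha .
\]
We write $K\in\cD$ if $K=\nabla_{x_0}\cdot\tilde K$ with $\tilde K\in\cK_0$. Since $\sigma=(1-\Delta)^4y$, a polynomial in $\sigma$ with kernel in $\cK_0$ is a polynomial in $y$ with kernel in $\cK_0$. We always estimate it in the second form.

Define $Q=Q_0+Q_1$ and $\Theta$ by
\begin{gather*}
Q_0(K,\tilde K)=\int\nabla K'\cdot\nabla\tilde K',\qquad Q_1(K,\tilde K)=\int\sigma\,\nabla K'\cdot\nabla\tilde K',\\
\Theta(K)=\frac12\int\vr(x)\,\nabla_x\cdot\nabla_{x'}K''(x,x')\big|_{x'=x}\,dx .
\end{gather*}
Let $\cU$ and $f$ be polynomials and put $W=U-\cU/\ve$. By the chain rule, $\nabla_if=\ve\nabla f'(x_i)$ and
\begin{align}
\ve\,\frac{\mathcal He^{-\cU/\ve}}{e^{-\cU/\ve}}&=\cE(\cU):=\frac12\int\sigma\Delta\cU'-\frac12Q(\cU,\cU)+\ve\Theta(\cU)+\frac12\langle\sigma,w*\sigma\rangle,\label{Eloc}\\
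\cL f&=\cL_\cU f+\ve\sum_i\nabla_iW\cdot\nabla f'(x_i),\label{Lf}
\end{align}
where $\cL_\cU f=-\frac12\int\sigma\Delta f'+Q(\cU,f)-\ve\Theta(f)$.

\subsection{The damped equation}

We solve $m\,\cU=\cE(\cU)$, with all operations on kernels performed on $\rr^d$. The leading term is $\frac12\langle\sigma,u*\sigma\rangle$, where $k^2\hat u^2+(k^2+m)\hat u=\hat w$. Explicitly,
\[
\lambda=\tfrac12\sqrt{(k^2+m)^2+4k^2\hat w},\qquad\hat u=\frac{\hat w}{\lambda+\frac12(k^2+m)} .
\]
Put $\omega_m=\frac12k^2+k^2\hat u=\lambda-\frac m2$. Let $P_t$ be the convolution with the function whose Fourier transform is $e^{-t\omega_m}$; we denote this function by $P_t$ too. The next two statements are proved in Section \ref{s6}.

\begin{lemma}\label{semi}
We have $\nabla u\in\cK_0$ and $\nabla^2u\in\cK_1$. For $t\ge1$, $a\in\{0,1\}$ and $b\in\{0,1,2\}$,
\[
\big\||x|^a\nabla^bP_t\big\|_{L^1}\le C|\log m|\,(1+mt)^C\,t^{a-b}.
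\]
For $t\le1$, $\|(1+|x|)P_t\|_{L^1}\le C|\log m|$ and $\|\nabla P_t\|_{L^1}\le Ct^{-1/2}$.
\end{lemma}

The {\em grade} of a term $\ve^lK$ with $K$ of degree $j$ is $j+3l$.

\begin{prop}\label{series}
Let $z\in[m,1]$. There are kernels $\cU_{j,l}$ ($j+3l\ge2$) and $f_{j,l}$ ($j\ge1$) of degree $j$, the latter with an extra variable, which do not depend on $\ve$ or $L$ and satisfy the following, uniformly in $z$.
\begin{enumerate}
\item[a)] The formal series $\cU=\sum\ve^l\cU_{j,l}$ and $f=\sum\ve^lf_{j,l}$ solve
\begin{equation}\label{formal}
m\,\cU=\cE(\cU),\qquad(\cL_\cU+z)f=\sigma(e^\Delta\phi),
\end{equation}
the second equation modulo terms of degree $0$. Moreover, $\cU_{2,0}=\frac12\langle\sigma,u*\sigma\rangle$, and $\cU$ does not depend on $z$.
\item[b)] $\nabla\cU_{j,l},\nabla f_{j,l}\in\cK_0$, \ $\nabla^2\cU_{j,l},\Theta(\cU_{j,l})\in\cK_1$, \ and $\nabla^2f_{j,l},\Theta(f_{j,l})\in\cD$.
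\item[c)] There are $S_{j,l},S^f_{j,l}\in\cK_0$ with
\[
\cU_{j,l}(\sigma)=\int_0^\infty e^{-mt}S_{j,l}(P_t\sigma)\,dt,\qquad f_{j,l}(\sigma)=\int_0^\infty e^{-zt}S^f_{j,l}(P_t\sigma)\,dt .
\]
\end{enumerate}
\end{prop}

From now on $\ve^B\le m\le\ve$ for a fixed $B$, so that $|\log m|\prec1$. We truncate $\cU$ and $f$ at a grade $M\ge32B$. Constants may depend on $B$ and $M$. The equations \eqref{formal} then hold up to finitely many terms of grade at least $M$ with kernels in $\cK_0$.

There is one more error on the torus. In $\Theta$, the kernel $K''(x,x')$ is replaced by $\sum_{a\in L\mathbb Z^d}K''(x,x'+a)$; the other operations commute with periodization. By b) and the Sobolev inequality in $x'$, the terms $a\neq0$ have norms $\prec L^{-1}$ for $\cU$. For $f$, their norms tend to zero as $L\to\infty$. Thus Proposition \ref{mom} gives, for $L\ge m^{-2}$,
\begin{equation}\label{res}
L^{-d}\,\E|\cE(\cU)-m\,\cU|\prec m^2 .
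\end{equation}

\subsection{Ground state energy}

Evaluate $L^{-d}m\,\cU$ at the constant field $\sigma=s$ and call the result
\[
a(s)=\sum a_{j,l}(m)\,s^j\ve^l .
\]
By Proposition \ref{series}~c), $a_{j,l}(m)\prec1$. For a translation invariant distribution of the particles, let $\mu$ be the spectral measure of $\sigma$:
\[
\mu=\sum_{k\neq0}\E\big|\ve L^{-d}\rho_k\big|^2\delta_k,\qquad I=\int\frac{\hat G^2}{\lambda}\,d\mu .
\]

\begin{lemma}\label{conv}
For every translation invariant distribution with $\|y(x)\|_p\le C_p\ve^{1/16}$ for all $p$, and small $\ve$,
\[
cmI-Cm\le L^{-d}\,\E[m\,\cU]-a(s)\le CmI+Cm,\qquad c>0 .
\]
\end{lemma}

\begin{proof}
Insert $\sigma=s+\tilde\sigma$ in Proposition \ref{series}~c) and expand. The terms without $\tilde\sigma$ give $a(s)$. The linear terms are multiples of $\int\tilde\sigma=0$. The term $\cU_{2,0}$ contributes in addition $\frac m2\int\hat u\,d\mu$. Since $\hat w(0)>0$ and $\hat w/(2\lambda)\le\hat u\le\hat w/\lambda$, we have
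\[
c\,\hat G^2/\lambda-C\hat G^2\le\hat u\le C\hat G^2/\lambda .
\]

Every other term contains two factors $\tilde y_t=P_t(y-s)$, and a further factor $\tilde y_t$, $s$ or $\ve$. Times $t>m^{-1}\log^2m$ contribute $O(\ve^\infty)$. For smaller $t$, Lemma \ref{semi} gives $\|\tilde y_t\|_p\prec\ve^{1/16}$. By \eqref{prod}, these terms are therefore
\[
\prec\ve^{1/20}\int_0^\infty me^{-mt}\|\tilde y_t\|_2^2\,dt+O(\ve^\infty)=\tfrac12\ve^{1/20}mI+O(\ve^\infty),
\]
because $m+2\omega_m=2\lambda$. Finally, $\int\hat G^2d\mu\le\|y\|_2^2\le1$.
\end{proof}

The following upper bound is proved in Section \ref{s52}.

\begin{lemma}\label{upper}
For small $\ve$, all sufficiently large $L$ and $|s|\le\ve$, we have $\fe\le a(s)+Cm$.
\end{lemma}

\begin{prop}\label{energy}
For small $\ve$, all sufficiently large $L$ and $|s|\le\ve$, the ground state satisfies
\[
|\fe-a(s)|\le Cm,\qquad\|\nabla_1W\|_2^2\le Cm,\qquad I\le C .
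\]
\end{prop}

\begin{proof}
Writing $\Psi=e^{-W}e^{-\cU/\ve}$, integrating by parts and using \eqref{Eloc}, we get
\[
\fe=L^{-d}\,\E\,\cE(\cU)+\tfrac12(1+s)\|\nabla_1W\|_2^2 .
\]
By \eqref{res} and Lemma \ref{conv}, $\fe\ge a(s)+cmI+\frac14\|\nabla_1W\|_2^2-Cm$. Compare this with Lemma \ref{upper}.
\end{proof}

\section{Computing the phonon velocity}\label{s4}

\subsection{Speed of sound}

We first remove the damping from the coefficients. Fix $j,l$, and take $B\ge2(j+l)+2$ and $M\ge j+3l$. Let $m$ be small and $m'\in[m/2,m]$. The number $\fe$ does not depend on the damping. So by Proposition \ref{energy}, the polynomials $a(s)$ built with $m$ and with $m'$ differ by $O(m)$ on the rectangle
\[
\tfrac14m^{1/B}\le\ve\le\tfrac12m^{1/B},\qquad|s|\le\tfrac14m^{1/B}.
\]
They have bounded degree in $(s,\ve)$. Rescaling the rectangle gives $|a_{j,l}(m)-a_{j,l}(m')|\le Cm^{1-(j+l)/B}$. Summing over dyadic $m$, we obtain a limit:
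\[
a_{j,l}(m)=a_{j,l}+O(m^{1/2}).
\]

At order $\ve^0$, the equation \eqref{formal} at a constant field gives $\frac\nu2s^2$, so $2a_{2,0}=\nu$. We define $c_j$ by the identity of formal series
\[
\Big(\sum_jc_j\kappa^j\Big)^2=2\sum_la_{2,l}\ve^l,\qquad c_0=\sqrt\nu .
\]
Then, for $M\ge3J+2$,
\begin{equation}\label{a2}
a''(0)=(c^{(J)})^2+O(\kappa^J+m^{1/2}).
\end{equation}

\begin{proof}[Proof of Theorem \ref{sound}]
Take $s=\kappa^J$ and $m=\ve^{3J}$. By \eqref{red} and Proposition \ref{energy}, the left-hand side equals
\[
s^{-2}\big(a(s)-2a(0)+a(-s)+O(m)\big)=a''(0)+O(\kappa^J).
\]
Now use \eqref{a2}.
\end{proof}

Let us compute $c_1$. Expand the $\ve^0$ part of $\cU$ around the constant field $s$, as a formal series in $s$, and let $\frac12\langle\tilde\sigma,u_s*\tilde\sigma\rangle$ be its quadratic term. By \eqref{Eloc} and \eqref{formal},
\[
(1+s)k^2\hat u_s^2+(k^2+m)\hat u_s=\hat w .
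\]
At a constant field, only $\Theta$ contributes to the order $\ve^1$. Therefore
\[
\sum_ja_{j,1}(m)s^j=\frac{1+s}2\int\frac{dk}{(2\pi)^d}k^2\hat u_s=\frac12\int\frac{dk}{(2\pi)^d}\Big(\sqrt{\lambda^2+sk^2\hat w}-\frac{k^2+m}2\Big).
\]
Taking the coefficient of $s^2$ and letting $m\to0$, we find
\[
a_{2,1}=-\frac1{16}\int\frac{dk}{(2\pi)^d}\frac{|k|^4\hat w^2}{\omega_\bg^3}.
\]
As $c_1\kappa=\ve a_{2,1}/\sqrt\nu$, this is \eqref{c1}.

\subsection{Resolvent of a density wave}

We turn to Theorem \ref{main}. Put $r=|k_0|$, $z=\ve^{2A+2}$ and $m=\ve^{60A}$, and take $M$ large. Then $m^{1/3}\le z\le\ve r^2$. Since $L\to\infty$, we may assume $|s|\le m$. Let $\phi$ be the periodization of a Schwartz function and $\psi=e^\Delta\phi$.

\begin{lemma}\label{resolv}
For large $L$ we have $(\cL+z)f=\sigma(\psi)+\mathrm{const}+Z$, where
\[
\|Z\|_2\prec m^{1/6}\|\phi\|_{L^1}.
\]
Moreover, $D(f)\prec\ve\|\phi\|_{L^2}^2$.
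\end{lemma}

\begin{proof}
By Propositions \ref{mom} and \ref{series}~b) and Minkowski's inequality,
\[
\|\partial^\alpha\nabla f'(x)\|_p\prec(\Gamma*|\phi|)(x)
\]
for some $\Gamma\ge0$ with $\int\Gamma\le1$. Divide $\Lambda_L$ into cubes $\square$ of side between $1$ and $2$. The Sobolev inequality gives $\|\sup_\square|\nabla f'|\|_p\prec\int_\square\Gamma*|\phi|$, for another such $\Gamma$. Also $\vr(\square)\le C(1+y(x))$ for $x\in\square$. Since $D(f)=\frac\ve2\E\int\vr|\nabla f'|^2$, Young's inequality gives the bound on $D(f)$.

The remainder of the truncated equation has norm $\prec m^2\|\phi\|_{L^1}$. It remains to bound the last term of \eqref{Lf}. We have $\|\nabla_1W\|_2\le Cm^{1/2}$ and $\|\nabla_1W\|_4\le C$, hence $\|\nabla_1W\|_3\le Cm^{1/6}$. The particles in $\square$ contribute at most
\[
\Big(\ve\sum_{x_i\in\square}|\nabla_iW|^3\Big)^{1/3}\cdot\vr(\square)^{2/3}\sup_\square|\nabla f'| .
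\]
Take the $L^3$ norm of the first factor and the $L^6$ norm of the second, and sum over the cubes.
\end{proof}

Write $f=\sigma(\beta*\phi)+f_{\rm nl}$, where $f_{\rm nl}$ collects the terms of degree at least $2$.

\begin{lemma}\label{nonlin}
For large $L$, $D(f_{\rm nl})\prec\ve^2\big(\|\nabla\phi\|_{L^2}^2+r^2\|\phi\|_{L^2}^2\big)$.
\end{lemma}

\begin{proof}
We first bound $\mu$ at small momenta. By Proposition \ref{series}~c), \eqref{prod} and $I\le C$,
\[
\|zf\|_2\prec\|\phi\|_{L^1}\Big(\int_0^\infty ze^{-zt}\|P_ty\|_2^2\,dt+m^2\Big)^{1/2}\prec z^{1/2}\|\phi\|_{L^1}.
\]
Take the covariance of the equation in Lemma \ref{resolv} with $\sigma(\psi)$. The term with $\cL$ is at most $D(f)^{1/2}D(\sigma(\psi))^{1/2}$, so
\[
\operatorname{Var}\sigma(\psi)\prec\ve\|\phi\|_{L^2}\|\nabla\phi\|_{L^2}+z\|\phi\|_{L^1}^2 .
\]
Choose $\hat\phi=e^{-k^2/q^2}$ with dyadic $q\in[r,2]$. This gives $\mu(|k|\le q)\prec\ve q^{d+1}+z\prec\ve q^2$. Together with $\|y\|_2^2\le C\ve$, it implies
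\[
\int\frac{\hat G^2}{k^2+r^2}\,d\mu\prec\ve .
\]
Hence $y=\dv\zeta+y_<$, where $\zeta=-\nabla(r^2-\Delta)^{-1}y$ and $y_<=r^2(r^2-\Delta)^{-1}y$ satisfy
\[
\|\zeta\|_2\prec\ve^{1/2},\qquad\|y_<\|_2\prec\ve^{1/2}r .
\]
All their moments are $O(1/r)$.

Now let $\phi$ be general. Every term of $\nabla f_{\rm nl}'(x)$ contains a factor $y$, and we insert the decomposition there. In the part with $\dv\zeta$ we integrate by parts. This produces a second gradient of $f_{j,l}$, which lies in $\cD$, so the derivative can be moved to $\phi$. The other factors $y$ are removed by \eqref{prod}. Thus
\[
\big\|(1+y(x'))^{1/2}\partial^\alpha\nabla f_{\rm nl}'(x)\big\|_2\prec\ve^{1/2}\,\Gamma*(|\nabla\phi|+r|\phi|)(x)
\]
for all $x,x'$, with $\int\Gamma\le1$. We conclude as for $D(f)$.
\end{proof}

\subsection{The phonon line}

\begin{lemma}\label{lin}
For $r/2\le|k|\le2r$ we have $e^{k^2}\Omega_J(k)\hat\beta(k)-1\prec\ve r$.
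\end{lemma}

\begin{proof}
Let $\frac12\langle\sigma,\mathsf u*\sigma\rangle$ and $\frac12\langle\sigma,\vartheta*\sigma\rangle$ be the parts of degree two of $\cU$ and of $\Theta(\cU)$. A part of degree one of $\cU$ has $\nabla\cU'=0$ and does not enter $Q$. So the part of degree two of the first equation in \eqref{formal} reads
\begin{equation}\label{quad}
k^2\hat{\mathsf u}^2+(k^2+m)\hat{\mathsf u}=\hat w+\ve\hat\vartheta+O(m).
\end{equation}
At $k=0$ this says that $a''(0)=m\hat{\mathsf u}(0)=\nu+\ve\hat\vartheta(0)+O(m)$. Since $\vartheta\in\cK_1$, we have $\hat\vartheta(k)-\hat\vartheta(0)\prec|k|$. Since $\nabla\cU_{2,l}\in\cK_0$, we have $\hat{\mathsf u}\prec|k|^{-1}$ and $\hat{\mathsf u}-\hat u\prec\ve|k|^{-1}$. In particular, $\Omega:=\frac12k^2+k^2\hat{\mathsf u}$ is positive. By \eqref{quad},
\[
\Omega^2-\omega_\bg^2-(a''(0)-\nu)k^2\prec\ve r^3 .
\]
Now $\Omega_J\asymp r$ and $\kappa^J\le\kappa r$, so \eqref{a2} yields $\Omega/\Omega_J-1\prec\ve r$.

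The part of degree one of the second equation in \eqref{formal} reads
\[
(z+\Omega)\hat\beta=e^{-k^2}+\ve\hat\vartheta_f+O(m),
\]
where $\vartheta_f$ is the part of degree one of $\Theta(f)$. As $\vartheta_f\in\cD$, we have $\hat\vartheta_f\prec|k|$. Since $z\le\ve r^2$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\hat\phi$ be a rescaled smooth bump, equal to $1$ for $|k-k_0|\le\kappa^{2A}$ and to $0$ for $|k-k_0|\ge2\kappa^{2A}$. For large $L$,
\[
\|\phi\|_{L^1}\le C,\qquad\|\phi\|_{L^2}^2\asymp L^{-d}\#\mathcal B\asymp\kappa^{2Ad},\qquad\|\nabla\phi\|_{L^2}\le2r\|\phi\|_{L^2}.
\]
The spectral theorem gives $D((\cL+z)^{-1}Z)\le\|Z\|_2^2/(4z)$. By Lemmas \ref{resolv} and \ref{nonlin} and the choice of $m$,
\[
D\big((\cL+z)^{-1}\sigma(\psi)-\sigma(\beta*\phi)\big)\prec\ve^2r^2\|\phi\|_{L^2}^2+m^{1/3}z^{-1}\prec\ve^2r^2\|\phi\|_{L^2}^2 .
\]
Different momenta are orthogonal, so the left-hand side equals
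\[
\frac{\ve(1+s)}{2L^d}\sum_k|k|^2|\hat\phi(k)|^2\int\Big|\frac{e^{-k^2}}{\omega+z}-\hat\beta(k)\Big|^2\pi_k(d\omega).
\]
By Lemma \ref{lin} and $\Omega_J\asymp|k|$, we obtain
\[
\frac1{\#\mathcal B}\sum_{k\in\mathcal B}\int\Big(\frac{\Omega_J(k)}{\omega+z}-1\Big)^2\pi_k(d\omega)\prec\ve r^2 .
\]
Finally, $|t^{-1}-1|\ge\frac12\min\{1,|t-1|\}$ for $t>0$, and $z/\Omega_J\le C\ve r$. This proves \eqref{mainest}.
\end{proof}

\section{Tail estimates}\label{s5}

\subsection{Proof of Proposition \ref{mom}}\label{s51}

For $|t|\le1$ let $H_t=H+t\,y(0)$. Up to a constant, this adds a one-body potential which is $O(\ve)$ in $C^2$. In Steps 1--3, the symbols $\Psi$, $U$, $E$ and $\E$ refer to the ground state of $H_t$. Put
\[
\Phi=w*\sigma,\qquad\tau=\E\Big[\ve\sum_i|\nabla_iU|^2\delta_{x_i}\Big].
\]

{\em Step 1: three inequalities.} Separating the first particle, we write
\[
H_t-E=\mathcal A-\tfrac12\Delta_1+\Phi(x_1)+O(\ve),
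\]
where $\mathcal A$ is the Hamiltonian of the other particles plus $\nu-E$, and $O(\ve)$ is a bounded function. Trial states constant in $x_1$ show that $\mathcal A\ge-C\ve$. Pairing $(H_t-E)\Psi=0$ with $\gamma(x_1)\Psi$, where $\gamma\ge0$, gives
\begin{equation}\label{R}
\frac12\int\gamma\tau+\E\int\gamma\Phi\vr\le\frac14\E\int\vr\,\Delta\gamma+C\ve\,\E\int\gamma\vr .
\end{equation}

Since $\hat w\ge0$, we have $\E\Phi(x_1)\ge-C\ve$, and hence $(\Psi|\mathcal A\Psi)\le C\ve$. Apply $H_t\ge E$ to the unsymmetrized function $g(x_1)\Psi(x_0,x_2,\dots,x_N)$ and integrate over $x_0$. The result is
\begin{equation}\label{Ins}
-\E\int g^2\Phi\le\frac12\int|\nabla g|^2+C\ve\int g^2 .
\end{equation}

Next, let $V$ be the potential of $H_t$. Then $(H_t-E)\nabla_1\Psi=-(\nabla_1V)\Psi$. Applying $H_t\ge E$ to $g(x_1)\nabla_1\Psi$ and integrating by parts, we get
\[
-\E\,\nabla_1\cdot(g^2\nabla_1V)\le\E|\nabla g|^2|\nabla_1U|^2 .
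\]
If $|\nabla g|\le Cg$, then $\nabla_1\cdot(g^2\nabla_1V)=\dv(g^2\nabla\Phi)(x_1)+O(\ve g^2)$. Thus
\begin{equation}\label{St}
\E\int g^2\,\nabla\sigma\cdot\nabla\Phi\le\int|\nabla g|^2\tau+C\ve\,\E\int g^2\vr .
\end{equation}
By periodizing $\gamma$ and $g^2$, these inequalities extend to decaying weights, with integrals over $\rr^d$.

{\em Step 2: averaged bounds.} Take $g(x)=(1+|x-x_*|^2/R^2)^{-2}$ with $R$ large and $x_*$ arbitrary. In Steps 2 and 3, $\|\cdot\|$ is the norm of $L^2(\rr^d)$. Put $T=\int g^2\tau$ and $Y=\E\|gy\|^2$.

Let $\theta$ be a Schwartz function and let $\sigma^\sharp$ stand for $\sigma$ or $\nabla\sigma$. Then
\begin{gather*}
\|g\,\theta*\sigma^\sharp\|\le C\|gy\|,\qquad\|\theta*(g\sigma^\sharp)-g\,\theta*\sigma^\sharp\|\le CR^{-1}\|gy\|,\\
\big|\langle g^2\sigma^\sharp,w*\sigma^\sharp\rangle-\langle g\sigma^\sharp,w*(g\sigma^\sharp)\rangle\big|\le CR^{-2}\|gy\|^2 .
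\end{gather*}
Indeed, the three kernels are $\theta(x-x')$, $(g(x')-g(x))\theta(x-x')$ and $\frac12(g(x)-g(x'))^2w(x-x')$. Write $\sigma=(1-\Delta)^4y$, move the derivatives to the kernels, and apply Schur's test using $|\partial^\alpha g|\le C_\alpha R^{-|\alpha|}g$. Consequently, if $|\hat\theta|^2\le C\hat w$, then
\begin{equation}\label{pos}
c\|g\,\theta*\sigma^\sharp\|^2\le\langle g^2\sigma^\sharp,w*\sigma^\sharp\rangle+CR^{-2}\|gy\|^2 .
\end{equation}
Fix a Schwartz function $\chi\ge0$ with $\int\chi=1$ and $\hat\chi$ supported where $\hat w\ge\nu/2$. Then \eqref{pos} applies to $w$, to $\chi*G$, and to all their derivatives.

Add \eqref{R} with $\gamma=g^2$ and \eqref{Ins}. Using \eqref{pos} and $\int g^2\vr\le C\int g^2(1+y)$, we obtain
\begin{equation}\label{TY}
T+\E\|g\,\chi*y\|^2\le C(R^{-2}+\ve)(R^d+Y).
\end{equation}

To control small scales, fix $x$ and put $\xi=\nabla y(x)/(1+y(x))$. Integration by parts gives
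\[
\E[\xi\cdot\nabla y(x)]=\ve\sum_i\E\big[G(x-x_i)(\nabla_i\cdot\xi-2\xi\cdot\nabla_iU)\big].
\]
Here $|\nabla_i\xi|\le C\ve G(x-x_i)/(1+y(x))$. By the Schwarz inequality,
\begin{equation}\label{fish}
\E\frac{|\nabla y|^2}{1+y}\le C(G*\tau+\ve).
\end{equation}
Since $\chi*G\ge cG$, we have $|\nabla y|\le C(1+y)\le C(1+\chi*y)$. Distinguishing the cases $\chi*y\le1$ and $\chi*y>1$, we find
\[
|\nabla y|^2\le C\frac{|\nabla y|^2}{1+y}+C|\chi*y|^2 .
\]
Also $\|g(y-\chi*y)\|\le C\|g\nabla y\|$. Hence $Y\le C(T+\ve R^d+\E\|g\,\chi*y\|^2)$. For large $R$ and small $\ve$, \eqref{TY} now gives
\begin{equation}\label{avg}
T+Y\le C(R^{-2}+\ve)R^d .
\end{equation}
For $t=0$, translation invariance and $R=\ve^{-1/2}$ yield $\|y(x)\|_2^2\le C\ve$.

{\em Step 3: pointwise bounds.} Take $R=\ve^{-1/4}$, and let $F$ be any derivative, possibly of order zero, of $\Phi$ or of $\chi*y$. By \eqref{St}, \eqref{pos} and \eqref{avg},
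\[
\E\|gF\|^2\le CR^{d-2},\qquad\E\|g\nabla F\|^2\le CR^{d-4}.
\]
Compare the averages of $F$ over concentric balls of dyadic radii between $1$ and $R$ by the Poincar\'e inequality. For $d\le3$ this gives
\[
\E\int_{|x-x_*|\le1}|F|^2\le CR^{3-d}\E\|g\nabla F\|^2+CR^{-d}\E\|gF\|^2\le CR^{-1}.
\]
As $x_*$ and the derivative are arbitrary, the Sobolev inequality gives $\E|F(x)|^2\le CR^{-1}$ for all $x$. In particular, $\E(1+y)^2\le C$.

Use \eqref{R} once more, with $\gamma$ a translate of $\chi*G$. We have $\int\vr\Delta\gamma=\int\sigma\Delta\gamma$ and $\int\gamma\Phi\vr=\int(1+y)(1-\Delta)^4(\gamma\Phi)$, and both have expectation $O(R^{-1/2})$. Thus $G*\tau\le CR^{-1/2}$. By \eqref{fish}, $\E|\nabla y|\le CR^{-1/4}$ everywhere. Therefore
\[
\E|y(0)|\le CR^{-1/4}=C\ve^{1/16}.
\]

{\em Step 4: moments.} We return to the ground state of $H$. By Step 3, the lowest eigenvalue of $H_{\pm1}$ is at least $E-C\ve^{1/16}$. In other words,
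\[
\pm y(0)\le H-E+C\ve^{1/16}.
\]
Test this on $y_\pm^p\Psi$, where $y_\pm$ are the positive and negative parts of $y(0)$ and $p\ge2$. Since $\sum_i|\nabla_iy|^2\le C\ve(1+y)$, we get
\[
\E y_\pm^{2p+1}\le C\ve^{1/16}\,\E y_\pm^{2p}+Cp^2\ve\,\E\big[y_\pm^{2p-2}(1+y_\pm)\big].
\]
H\"older's inequality gives $\|y_\pm\|_{2p+1}\le C_p\ve^{1/16}$.

Finally, $\mathcal A+C\ve$ and $-\Delta_1$ are commuting nonnegative operators. Hence
\[
\|\tfrac12\Delta_1\Psi\|_{L^2}\le\|\Phi(x_1)\|_2+C\ve\le C .
\]
An integration by parts gives $\int\Psi^{-2}|\nabla_1\Psi|^4=\int\Psi^{-1}\nabla_1\cdot(|\nabla_1\Psi|^2\nabla_1\Psi)$. By the Schwarz inequality, $\|\nabla_1U\|_4^4\le C\|\nabla_1^2\Psi\|_{L^2}^2\le C$. \qed

\subsection{Proof of Lemma \ref{upper}}\label{s52}

{\em Step 1: a box of polynomial size.} We first prove the bound for a torus of side $\ell\in[m^{-2},2m^{-2}]$ and $|s|\le2\ve$. Start the particles independently and uniformly, and let them follow
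\[
dX_i=-\nabla\cU'(X_i)\,dt+dB_i ,
\]
where $B_i$ are independent Brownian motions. In Steps 1 and 2, $\E$ refers to this process. Put
\[
\mathsf c(t)=\E\Big[\frac12\sum_i|\nabla\cU'(X_i)|^2+\frac1{2\ve}\langle\sigma,w*\sigma\rangle\Big](X_t).
\]
Apply the Feynman--Kac formula to $(1|e^{-T\mathcal H}1)$. Girsanov's theorem and Jensen's inequality give $T\inf\operatorname{sp}\mathcal H\le\int_0^T\mathsf c$. By It\^o's formula and \eqref{Eloc},
\[
\ve\mathsf c(t)=\E\,\cE(\cU)(X_t)-\frac d{dt}\E\,\cU(X_t).
\]
Multiplying the inequality by $m^2e^{-mT}$ and integrating over $T>0$, we obtain
\begin{equation}\label{ctrl}
\ell^d\fe\le\E[m\,\cU(X_0)]+\int_0^\infty me^{-mt}\,\E[\cE(\cU)-m\,\cU](X_t)\,dt .
\end{equation}
For independent particles, $\|y\|_p\le C_p\ve^{1/2}$ and $I\le C\ve|\log m|$. By Lemma \ref{conv}, the first term is at most $\ell^d(a(s)+Cm)$.

Put $T=m^{-1}\log^2m$. In Step 2 we show that, with probability $1-O(\ve^\infty)$,
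\begin{equation}\label{good}
\|y_t\|_{L^\infty}\le\ve^{1/3}\quad\text{for all }t\le T .
\end{equation}
On this event, $\cE(\cU)-m\,\cU\prec m^2\ell^d$ for $t\le T$. For every configuration it is bounded by a power of $\ve^{-1}$, because $\|y\|_{L^\infty}\le C\ve N$. Since $e^{-mT}=O(\ve^\infty)$, \eqref{ctrl} gives $\fe\le a(s)+Cm$.

{\em Step 2: proof of \eqref{good}.} Put $\mathcal J=\vr\nabla\cU'-\nabla u*\sigma$. The formulas of It\^o and Duhamel give
\begin{gather*}
y_t=P_ty_0+\int_0^t\dv P_{t-t'}(G*\mathcal J_{t'})\,dt'+\mathcal M_t,\\
\mathcal M_t(x)=-\ve\sum_i\int_0^t\nabla(P_{t-t'}G)(x-X_i(t'))\cdot dB_i(t').
\end{gather*}
With probability $1-O(\ve^\infty)$ we have $\|y_0\|_{L^\infty}\le\ve^{2/5}$, by the moment bounds on a fine grid. Let $\mathfrak t$ be the first time at which $\|y_t\|_{L^\infty}\ge\ve^{1/3}$, and consider $t\le\min\{\mathfrak t,T\}$.

Each term of $\mathcal J$ is at least quadratic in $(\sigma,\ve)$. The properties of $G$ give $\|G*(\sigma b)\|_{L^\infty}\le C\|y\|_{L^\infty}\|b\|_{C^8}$. Hence $\|G*\mathcal J\|_{L^\infty}\prec\ve^{2/3}$. By Lemma \ref{semi}, the first two terms of $y_t$ are $\prec\ve^{2/5}$.

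For fixed $(x,t)$, the stochastic integral stopped at $\mathfrak t$ has quadratic variation at most
\[
C\ve\int_0^T\min\{\|P_{t'}\|_{L^1},\|\nabla P_{t'}\|_{L^1}\}^2dt'\prec\ve .
\]
By the exponential martingale inequality, it is at most $\ve^{2/5}$ with probability $1-O(\ve^\infty)$. This holds simultaneously on a space-time grid whose spacing is any fixed power of $\ve$.

The drift, and the Lipschitz constants of $y(x)$ in $x$ and in the configuration, are bounded by powers of $\ve^{-1}$. So for a fine enough grid, $y$ varies by at most $\ve$ within each cell, with probability $1-O(\ve^\infty)$. Then $\|y_t\|_{L^\infty}\prec\ve^{2/5}$ up to time $\min\{\mathfrak t,T\}$, which forces $\mathfrak t>T$.

{\em Step 3: tiling.} For large $L$ choose an integer $K$ with $\ell=L/K\in[m^{-2},2m^{-2}]$. Let $\Psi_0$ be the ground state of $N_0=\lfloor N/K^d\rfloor$ particles on $\Lambda_\ell$, with energy $E_0$, density $n_0$ and periodic pair density $\rho_2$.

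Choose $q\ge0$ with $|\nabla q|\le C$ and $\sum_{a\in\ell\mathbb Z^d}q(x-a)^2=1$, equal to the indicator of the cube $\Lambda_\ell$ outside a unit layer around its boundary. For each of the $K^d$ cells $a$, put $N_0$ particles in the state $\Psi_0\prod_iq(x_i-a)$. Put the fewer than $K^d$ remaining particles in the constant function. The product is a normalized, unsymmetrized trial state.

Because the translates of $q^2$ sum to $1$, the kinetic energy per cell exceeds that of $\Psi_0$ by $n_0\int|\nabla q|^2\le Cn\ell^{d-1}$. The remaining particles cost $O(K^d)$. As $L\to\infty$, the interaction energy per volume of the cells is
\[
\frac\ve2\int_{\rr^d}w\,\big(\theta\rho_2+(1-\theta)n_0^2\big)+o(1),\qquad\theta(x)=\ell^{-d}\int q(x')^2q(x+x')^2dx' .
\]
For $\Psi_0$ itself it is $\frac\ve2\int_{\rr^d}w\rho_2$. We have $0\le1-\theta(x)\le C(1+|x|)/\ell$. By Proposition \ref{mom}, the integral of $\rho_2$ over a unit ball is at most $Cn^2$. Therefore
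\[
L^{-d}E\le\ell^{-d}E_0+Cn/\ell+o(1).
\]
The values of $s$ in the two boxes differ by at most $\ve\ell^{-d}$. The lemma follows from \eqref{red} and Step 1. \qed

\section{Estimates on the kernels}\label{s6}

\subsection{Proof of Lemma \ref{semi}}

By Assumption \ref{ass}, uniformly in $m$,
\[
\lambda\asymp(m+|k|)(1+|k|),\qquad|\partial^\alpha\lambda|\le C_\alpha\lambda\,(m+|k|)^{-|\alpha|}.
\]
Use a smooth dyadic partition of unity into the ball $|k|\le2m$, to which we assign $q=m$, and the shells $|k|\asymp q=2^jm$. Suppose that $\hat F$ is supported in one piece and $|\partial^\alpha\hat F|\le\Gamma q^{-|\alpha|}$ for $|\alpha|\le d+2$. Then scaling gives $\||x|^aF\|_{L^1}\le C\Gamma q^{-a}$ for $a=0,1$.

For $\hat u$ we can take $\Gamma=C_pq^{-1}(1+q)^{-p}$ with any $p$. There are $O(|\log m|)$ pieces with $q\le1$. This proves the claims on $u$, and also $\|\Delta u\|_{L^1}\le C$. For $t\le1$, the bounds on $P_t$ follow by expanding the second exponential in $P_t=e^{t\Delta/2}\exp(t\,\Delta u*\,)$.

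Let $t\ge1$. Since $1+t\lambda\le(1+mt)(1+t\omega_m)$, for $e^{-t\omega_m}$ we can take $\Gamma=C(1+mt)^C(1+tq)^{-3}$. Summing $\Gamma q^{b-a}$ over the pieces proves the bound when $b\ge a$. If $a=1$ and $b=0$, the pieces with $q\ge1/t$ contribute at most $Ct(1+mt)^C$. On the others, write $e^{-t\omega_m}=1+(e^{-t\omega_m}-1)$. The first term sums to a bump of width $1/t$ and contributes $Ct$. The second has $\Gamma=Ctq$, so each piece contributes $Ct$. \qed

\subsection{Proof of Proposition \ref{series}}

Let $\cL_0K=\int(\omega_m(-i\nabla)\sigma)K'$. On kernels of degree $j$, the inverse of $z+\cL_0$ is
\[
R_zS=\int_0^\infty e^{-zt}P_t^{\otimes j}S\,dt,
\]
where $P_t$ acts on the variables paired with $\sigma$. Write $\cU=\cU_{2,0}+\tilde\cU$. The equations \eqref{formal} become
\begin{align*}
(m+\cL_0)\tilde\cU&=-\tfrac12Q_0(\tilde\cU,\tilde\cU)-\tfrac12Q_1(\cU,\cU)+\ve\Theta(\cU),\\
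(z+\cL_0)f&=\sigma(e^\Delta\phi)-Q_0(\tilde\cU,f)-Q_1(\cU,f)+\ve\Theta(f).
\end{align*}
The series $\tilde\cU$ starts at grade $3$. So in each equation, the right-hand side in a given grade involves only lower grades of the unknown. This defines the kernels recursively and proves a). It also gives the formulas in c), with $S_{j,l}$ and $S^f_{j,l}$ the terms on the right. For the leading term, $2\lambda\hat u=\hat w+k^2\hat u^2$, so we take $S_{2,0}$ with Fourier transform $\frac12(\hat w+k^2\hat u^2)$.

The bounds follow by induction from Lemma \ref{semi} and the next two lemmas. The induction for $f$ starts from the Gaussian kernel of $\sigma(e^\Delta\phi)$, for which $\nabla_{x_1}=-\nabla_{x_0}$.

\begin{lemma}
Let $z\in[m,1]$ and $S\in\cK_0$. Then $\nabla R_zS\in\cK_0$. If $\nabla S$ lies in $\cK_1$, resp.\ $\cD$, then so does $\nabla^2R_zS$.
\end{lemma}

\begin{proof}
For $t\le1$, put all derivatives on $S$. For $t\ge1$, put one gradient on $\mathbf P=P_t^{\otimes j}$, and use
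\[
\int_1^\infty e^{-zt}(1+mt)^Ct^{-1}dt\le C|\log m| .
\]
This proves the claims on $\cK_0$ and $\cD$. For $\cK_1$, let $X$ be a component of $x_a-x_b$. Then
\[
X\,\partial_i\partial_l(\mathbf P*S)=\partial_i\mathbf P*(X\partial_lS)+\partial_l(X\partial_i\mathbf P)*S .
\]
By Lemma \ref{semi}, both $\partial_i\mathbf P$ and $\partial_l(X\partial_i\mathbf P)$ have $L^1$ norm at most $C|\log m|^C(1+mt)^Ct^{-1}$. Further derivatives are put on $S$.
\end{proof}

The last lemma contains the Galilean cancellation.

\begin{lemma}
Suppose that $K$ has no extra variable, $\nabla K\in\cK_0$ and $\nabla^2K\in\cK_1$. Let $\mathcal C$ be $\cK_1$ if $\tilde K$ has no extra variable, and $\cD$ if it has one. Suppose that $\nabla\tilde K\in\cK_0$ and $\nabla^2\tilde K\in\mathcal C$. Then, for $i=0,1$,
\[
\Theta(\tilde K)\in\mathcal C,\qquad Q_i(K,\tilde K)\in\cK_0,\qquad\nabla Q_i(K,\tilde K)\in\mathcal C .
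\]
\end{lemma}

\begin{proof}
The kernels of $\Theta(\tilde K)$ come from restricting $\nabla^2\tilde K$ to a diagonal, which costs $d$ derivatives by the Sobolev inequality. The kernel of $Q_1$ is a product of $\nabla K$ and $\nabla\tilde K$ sharing one variable, and in $Q_0$ this variable is integrated out. This proves the first two claims.

For the third, put $b=\nabla\tilde K'$. Differentiation shows that $\nabla Q_1'(x)$ is the sum of
\begin{equation}\label{half}
\nabla^2K'(x)\,b(x)+\int\sigma(x')\nabla_x\nabla_{x'}K''(x,x')\,b(x')\,dx'
\end{equation}
and the same expression with $K$ and $\tilde K$ exchanged. By translation invariance, $\int\sigma\nabla K'=0$. Taking a functional derivative and a gradient of this identity, we see that \eqref{half} vanishes for constant $b$. Hence it equals
\begin{equation}\label{gal}
\int\sigma(x')\nabla_x\nabla_{x'}K''(x,x')\big(b(x')-b(x)\big)\,dx' .
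\end{equation}
For $Q_0$ the same formula holds with $\sigma(x')$ replaced by $1$, since $\int\nabla_{x'}K''dx'=0$. We will use
\begin{equation}\label{ftc}
b(x')-b(x)=(x'-x)\cdot\int_0^1\nabla b(x_t)\,dt,\qquad x_t=x+t(x'-x).
\end{equation}

Suppose that $\mathcal C=\cD$. Then $\nabla b$ is a divergence in $x_0$, and the factor $x'-x$ is absorbed by the weight on $\nabla^2K$. So \eqref{gal} lies in $\cD$. The exchanged expression contains $\nabla^2\tilde K$ in both terms, and lies in $\cD$ as it stands.

Suppose that $\mathcal C=\cK_1$. By symmetry it suffices to treat \eqref{gal}. Let $\mathbf x$ denote the remaining variables of the kernel $b(x,\mathbf x)$. The weight of all variables is at most the weight of the variables of $K$ plus $\varpi(x,\mathbf x)$. The first part is controlled by $\nabla^2K\in\cK_1$. For the second part it is enough to show that
\[
\int\varpi(x,\mathbf x)\,|b(x',\mathbf x)-b(x,\mathbf x)|\,d\mathbf x\le C|\log m|^C\,|x'-x| .
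\]
On the set where $\varpi(x,\mathbf x)\le2|x'-x|$, bound the two terms separately, using $\nabla\tilde K\in\cK_0$. Elsewhere $\varpi(x,\mathbf x)\le2\varpi(x_t,\mathbf x)$, and we use \eqref{ftc} and $\nabla^2\tilde K\in\cK_1$.

Derivatives in $\mathbf x$, and derivatives falling on $K$, do not change this argument. If a derivative in $x$ or $x'$ falls on $b(x')-b(x)$, then both factors lie in $\cK_1$, and so does their product.
\end{proof}

\end{document}
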